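# The approximation property of Sobolev spaces on arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1\le p<\infty$. We prove that $W^{k,p}(\Omega)$ has the approximation property for every domain $\Omega\subset\mathbb R^n$ if and only if $p=2$, or $n=1$, or $(n,k)=(2,1)$. For every open planar set, $W^{1,p}$ and $BV$ have the bounded approximation property with an absolute constant. In dimensions $n\ge3$ the counterexamples are bounded and homeomorphic to a ball.

## 1. Introduction

All spaces are real, and a domain is a connected open set. A Banach space has the *approximation property* (AP) if finite rank operators approximate its identity uniformly on compact sets. It has the *bounded approximation property* (BAP) with constant $C$ if these operators can be taken of norm at most $C$. Both properties pass to complemented subspaces, and a space with a Schauder basis has BAP.

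**Previous results.** On regular domains, Sobolev spaces have Schauder bases [FJN]. If $\Omega$ admits a bounded linear extension operator, then $W^{k,p}(\Omega)$ is isomorphic to $W^{k,p}(\mathbb R^n)$ [PW], and so has BAP. Alberti, Csörnyei, Pełczyński and Preiss [ACPP] proved BAP for $BV(\mathbb R^n)$.

Without boundary regularity, the best result I know is due to Roginskaya and Wojciechowski [RW]: $W^{1,1}(\Omega)$ has BAP for every bounded, simply connected planar domain. I know of no earlier example of a domain on which some $W^{k,p}$, $p<\infty$, fails AP.

**New results.** The first theorem removes all hypotheses on the planar set in [RW], and covers every finite $p$ as well as $BV$.

**Theorem A.** *For every open set $\Omega\subset\mathbb R^2$, the spaces $W^{1,p}(\Omega)$, $1\le p<\infty$, and $BV(\Omega)$ have BAP with an absolute constant. For $1<p<\infty$ the constant can be taken to be $1$.*

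The second shows that neither the dimension nor the order can be raised. Call a closed subspace of $\ell_p$ *admissible* if $p>1$, or if $p=1$ and it is weak\*-closed in $\ell_1=c_0^*$.

**Theorem B.** *Let $1\le p<\infty$ and let $X\subset\ell_p$ be admissible.*

1. *If $n\ge3$ and $k\ge1$, there is a bounded domain $\Omega\subset\mathbb R^n$, homeomorphic to an open ball, such that $X$ is isomorphic to a complemented subspace of $W^{k,p}(\Omega)$. If $k=p=1$, this subspace is also complemented in $BV(\Omega)$.*
2. *If $k\ge2$, there is a bounded domain $\Omega\subset\mathbb R^2$ such that $X$ is isomorphic to a complemented subspace of $W^{k,p}(\Omega)$.*

**Corollary C.** *For $n,k\ge1$ and $1\le p<\infty$, the following are equivalent:*

- *$W^{k,p}(\Omega)$ has BAP for every domain $\Omega\subset\mathbb R^n$;*
- *$W^{k,p}(\Omega)$ has AP for every bounded domain $\Omega\subset\mathbb R^n$;*
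- *$p=2$, or $n=1$, or $(n,k)=(2,1)$.*

In every other case, therefore, some $W^{k,p}(\Omega)$ has no Schauder basis. The proof also gives a bounded topological ball in $\mathbb R^3$ on which both $W^{1,1}$ and $BV$ fail AP. We do not treat $p=\infty$. The domains in Theorem B(2) are infinitely connected.

**Sources of the methods.** Theorem A combines the Lee–Naor extension theorem [LN] with a minimax argument of the kind used for vertex sparsifiers [MM]. Lemma 1 is related to linear extension on trees, proved for radial weights in [FK] and for arbitrary weights in [YYZ, Theorem 2.1], both for $1<p<\infty$. Proposition 5 adapts the linear lifting of Godefroy and Kalton [GK], which Godefroy and Ozawa [GO] used to find a compact metric space whose Lipschitz-free space fails AP. The domains elaborate the classical "rooms and passages" idea.

## 2. Proof of Theorem A

For a graph $G=(V,E)$ with positive vertex weights $m_x$ and positive edge weights $w_{xy}$, put
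$$\mathcal E(f)=\sum_{xy\in E}w_{xy}|f(x)-f(y)|^p,\qquad \|f\|_G^p=\sum_{x\in V} m_x|f(x)|^p+\mathcal E(f).$$
Let $W(G)$ be the Banach space of functions with $\|f\|_G<\infty$.

We use the following case of the theorem of Lee and Naor [LN] on graphs with an excluded minor.

> There is an absolute constant $L$ with the following property. Give a finite connected graph with no $K_6$ minor arbitrary positive edge lengths and the shortest-path metric. Then every $1$-Lipschitz map from a set of vertices into a Banach space has an $L$-Lipschitz extension to all vertices.

**Lemma 1.** *Let $G$ be finite and planar, and let $S\subset V$. There is a linear operator $T$ on $W(G)$ with $\|T\|\le2L$ such that $Tf=f$ on $S$ and $Tf$ depends only on $f|_S$.*

*Proof.* Let $\mathcal T$ be the affine space of linear operators with the last two properties. Add a vertex $o$, joined to each $x$ by an edge of weight $m_x$, and put $f(o)=0$ for all functions. The new graph has no $K_6$ minor, and its edge energy is $\|f\|_G^p$.

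Suppose $F=(f_1,\dots,f_N):V\cup\{o\}\to\ell_p^N$ is injective. We claim that some $T\in\mathcal T$ satisfies
$$\sum_i\|Tf_i\|_G^p\le L^p\sum_i\|f_i\|_G^p.\tag{1}$$
Give each edge $xy$ the length $\|F(x)-F(y)\|_p$, and let $d$ be the path metric. Let $Z$ be the dual of the space of $d$-Lipschitz functions on $S\cup\{o\}$ vanishing at $o$. The evaluation map $S\cup\{o\}\to Z$ is $1$-Lipschitz, so it has an $L$-Lipschitz extension $\Phi$. Put $Tf(x)=\langle\Phi(x),f|_{S\cup\{o\}}\rangle$.

For every norm-one functional $\xi$ on $\ell_p^N$, the function $\xi\circ F$ is $1$-Lipschitz, so $T(\xi\circ F)$ is $L$-Lipschitz. Thus on each edge
$$\|(Tf_i(x)-Tf_i(y))_i\|_p\le L\,d(x,y)\le L\|F(x)-F(y)\|_p.$$
Summing the weighted $p$-th powers gives (1).

Put $e_x=\mathbf 1_x/\|\mathbf 1_x\|_G$, and consider the compact convex set
$$\mathcal K=\Big\{T\in\mathcal T:\ |V|^{-1}\sum_x\|Te_x\|_G^p\le2L^p\Big\}.$$
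Given unit vectors $f_1,\dots,f_N$ and a probability vector $\theta$, apply (1) to the functions $\theta_i^{1/p}f_i$ together with all $|V|^{-1/p}e_x$. This gives $T\in\mathcal K$ with $\sum_i\theta_i\|Tf_i\|_G^p\le2L^p$.

The last sum is convex in $T$ and linear in $\theta$. By the minimax theorem, some $T\in\mathcal K$ has $\max_i\|Tf_i\|_G^p\le2L^p$. By compactness, one $T$ works for all unit vectors. ∎

**Lemma 2.** *If $G$ is countable, locally finite and planar, then $W(G)$ has BAP with constant $2L+2$.*

*Proof.* Let $S\subset V$ be finite. Let $S^\circ$ consist of the vertices of $S$ whose neighbours all lie in $S$, and let $G'$ be the graph induced on $V\setminus S^\circ$.

Apply Lemma 1, with the set $S\setminus S^\circ$, to finite induced subgraphs exhausting $G'$. Each matrix entry of the resulting operators stays bounded, since all $m_x>0$. A diagonal subsequence and Fatou's lemma give an operator $T$ on $W(G')$ with the properties in Lemma 1.

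Define $P_Sf=f$ on $S$ and $P_Sf=T(f|_{G'})$ on $G'$. Then $P_S$ has finite rank. The function $f-P_Sf$ vanishes on $S$, and every edge with an endpoint outside $S$ belongs to $G'$. Hence
$$\|f-P_Sf\|_G\le(2L+1)\|f\|_{G'}.$$
As $S\uparrow V$, local finiteness gives $S^\circ\uparrow V$, so the right side tends to $0$. ∎

*Proof of Theorem A.* All constants in this proof are absolute. Take a Whitney decomposition of $\Omega$ into dyadic squares [St, Ch. VI, §1], and subdivide squares of side greater than $1$ into unit squares. If $\Omega=\mathbb R^2$, use the unit grid.

Write $l_Q$ for the side of $Q$, and $Q^*$ for the concentric open square of side $9l_Q/8$. Touching squares have comparable sides. The sets $Q^*$ lie in $\Omega$, have bounded overlap, and meet only squares touching $Q$. Take a partition of unity $\varphi_Q\in C_c^\infty(Q^*)$ with $|\nabla\varphi_Q|\le C/l_Q$.

Let $G$ have the squares as vertices, with two squares adjacent if they share a segment. This graph is planar and locally finite. Put $m_Q=l_Q^2$ and $w_{QR}=\min(l_Q,l_R)^{2-p}$.

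Let $Z=W^{1,p}((0,1)^2)$, let $\theta_Q$ be the homothety from $(0,1)^2$ onto $Q^*$, and let $u_Q$ be the mean of $u$ on $Q^*$. Define
$$Au=\Big((u_Q)_Q,\ \big(l_Q^{2/p-1}(u-u_Q)\circ\theta_Q\big)_Q\Big),$$
$$B(a,g)=\sum_Q\varphi_Q\big(a_Q+l_Q^{1-2/p}g_Q\circ\theta_Q^{-1}\big).$$
Then $BAu=u$.

Poincaré's inequality gives $\|u-u_Q\|_{L^p(Q^*)}\le Cl_Q\|\nabla u\|_{L^p(Q^*)}$. For adjacent squares $|Q^*\cap R^*|\ge c\,l_Q^2$, so also
$$|u_Q-u_R|\le Cl_Q^{1-2/p}\|\nabla u\|_{L^p(Q^*\cup R^*)}.$$
Therefore $A:W^{1,p}(\Omega)\to W(G)\oplus\ell_p(Z)$ has norm at most $C$.

On a square $R$ we have $\nabla\sum_Q a_Q\varphi_Q=\sum_Q(a_Q-a_R)\nabla\varphi_Q$, and only squares touching $R$ contribute. Touching squares are adjacent or have a common neighbour. This bounds the first part of $B$. The second part is bounded by scaling, bounded overlap and $l_Q\le1$. Thus $\|B\|\le C$.

The space $Z$ has BAP with an absolute constant: reflect evenly to a torus and take Fejér means. The same is then true of $\ell_p(Z)$. Lemma 2 and $BA=I$ now give the assertion for $W^{1,p}(\Omega)$.

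For $BV(\Omega)$, use the same formulas with $p=1$ and $Z=BV((0,1)^2)$. This $Z$ is complemented in $BV(\mathbb R^2)$, so it has BAP by [ACPP].

Finally, a separable reflexive space with AP has BAP with constant $1$ [LT, I, 1.e.15]. ∎

## 3. Subspaces of $\ell_p$ and graphs

**Lemma 3.** *For $1\le p<\infty$, $p\ne2$, some admissible subspace of $\ell_p$ fails AP.*

*Proof.* A closed subspace $Y\subset\ell_p$ without AP exists by theorems of Davie and Figiel for $p>2$, and of Szankowski for $p<2$ [LT, I, 2.d.6; II, 1.g.4]. Only $p=1$ needs more.

By Grothendieck's criterion [LT, I, 1.e.4], failure of AP is equivalent to the existence of $y_j\in Y$ and $\phi_j\in Y^*$ with
$$\|\phi_j\|\le1,\qquad\sum_j\|y_j\|<\infty,\qquad \sum_j\phi_j(y)y_j=0\ \ (y\in Y),\qquad\sum_j\phi_j(y_j)\ne0.$$
Choose $0<d_i\le1$ with $d_i\to0$ and $\sum_i d_i^{-1}\sum_j|y_j(i)|<\infty$. Let $D=\operatorname{diag}(d_i)$ and $X=\{a\in\ell_1:Da\in Y\}$.

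The space $X$ is the annihilator of $D^*Y^\perp\subset c_0$, so it is weak\*-closed. Since $D$ is injective, the vectors $D^{-1}y_j$ and functionals $\phi_j\circ D$ satisfy the same criterion in $X$. ∎

Corollary C follows from Lemma 3 and Theorems A and B. Indeed, $W^{k,2}(\Omega)$ is a Hilbert space, and an interval is an extension domain.

It remains to prove Theorem B. Fix an admissible $X\subset\ell_p$, which we may assume infinite-dimensional.

**Lemma 4.** *There are finitely supported linear functionals $v_1,v_2,\dots$ on $\mathbb R^{\mathbb N}$, including all coordinate functionals, such that*
$$X=\Big\{a\in\mathbb R^{\mathbb N}:\sum_m|v_m(a)|^p<\infty\Big\},$$
*and $\|a\|_p^p\le\sum_m|v_m(a)|^p\le2\|a\|_p^p$ for $a\in X$.*

*Proof.* Write $X=\bigcap_{j\ge1}\ker r_j$, with $r_j\in\ell_{p'}$ if $p>1$ and $r_j\in c_0$ if $p=1$. Choose finitely supported $r_{j,i}$ with $\|r_{j,i}-r_j\|\le2^{-i-j}$, and list them together with the coordinate functionals.

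If $a\in X$, then $|r_{j,i}(a)|\le2^{-i-j}\|a\|_p$. Conversely, if the sum is finite, then $a\in\ell_p$ and $r_j(a)=\lim_i r_{j,i}(a)=0$. ∎

**Proposition 5.** *There are a graph with countably infinitely many weighted edges and no loops or isolated vertices, a linear map $a\mapsto\hat a$ from $X$ to functions on its vertices, and a linear map $P:\{f:\mathcal E(f)<\infty\}\to X$, such that for some constant $K$*
$$\|\hat a\|_\infty^p+\mathcal E(\hat a)\le K\|a\|^p,\qquad\|Pf\|^p\le K\mathcal E(f),\qquad P\hat a=a.$$
*Multiple edges and infinite degrees are allowed.*

*Proof.* Regard the $v_i$ as elements of $X^*$. Put $E_m=\operatorname{span}(v_1,\dots,v_m)$ and $E=\bigcup_m E_m$. For $a\in X$ and $z\in X^*$, let $\hat a(z)=z(a)$.

Write $[z]$ for the Dirac mass at $z$. Let $\mathcal F_0$ be the space of finitely supported signed measures of total mass zero on the closed unit ball of $X^*$, with the transportation norm
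$$\|\nu\|=\inf\Big\{\sum_s|c_s|\,\|y_s-z_s\|:\ \nu=\sum_s c_s([y_s]-[z_s])\Big\},$$
where the sums are finite. Let $\mathcal F$ be its completion. Lipschitz functions act continuously on $\mathcal F$.

*A linear lifting.* Take independent real random variables $t_i$ with smooth compactly supported densities $\varphi_i$, such that $\sum_i\|t_i\|_\infty\|v_i\|\le1/2$. Put $\zeta=\sum_i t_iv_i$ and
$$\Phi(v)=\mathbb E\big([\zeta+v]-[0]\big)\in\mathcal F\qquad(\|v\|\le1/2).$$
If $v=\sum_{i\le m}b_iv_i$, a change of variables puts all dependence on $b$ into the scalar density $\prod_{i\le m}\varphi_i(t_i-b_i)$. Thus $\Phi(v)$ is a smooth function of small $b\in\mathbb R^m$. It follows that
$$Uv=\lim_{h\downarrow0}h^{-1}\,\mathbb E\big([\zeta+hv]-[\zeta]\big)$$
exists in norm and is linear in $v\in E$. Also $(Uv)(\hat a)=v(a)$.

Approximating the expectation, choose finite convex combinations
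$$\mu_i=\sum_s\alpha_{is}h_i^{-1}\big([z_{is}+h_iv_i]-[z_{is}]\big)\in\mathcal F_0,\qquad\|\mu_i-Uv_i\|\le2^{-i}.$$
Approximating $U$ on a basis of $E_m$, choose linear maps $U_m:E_m\to\mathcal F_0$ with $\|U_mv_i-Uv_i\|\le2^{-m}$ for $i\le m$.

Let $\mathcal N$ be the indexed family consisting of all $U_iv_i-\mu_i$ and all $U_{m+1}v_i-U_mv_i$ with $i\le m$. Its norms are summable. We can therefore write each member as a finite sum of nonzero terms $c_s([y_s]-[z_s])$, so that over all these terms
$$A:=\sum_s|c_s|d_s<\infty,\qquad d_s=\|y_s-z_s\|.$$

*The graph.* If $v_i\ne0$ in $X^*$, join $z_{is}$ to $z_{is}+h_iv_i$ with weight $\alpha_{is}h_i^{-p}$. Also join each $y_s$ to $z_s$ with weight $|c_s|d_s^{1-p}$. The vertices are the endpoints of these edges. Then $\|\hat a\|_\infty\le\|a\|$ and
$$\mathcal E(\hat a)\le\sum_i|v_i(a)|^p+A\|a\|^p\le(2+A)\|a\|^p.$$

If $\mathcal E(f)<\infty$, the inequalities of Jensen and Hölder give
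$$\sum_i|\mu_i(f)|^p\le\mathcal E(f),\qquad\sum_{\nu\in\mathcal N}|\nu(f)|\le A^{1-1/p}\mathcal E(f)^{1/p}.$$
By telescoping, $L_f(v)=\lim_m(U_mv)(f)$ exists for $v\in E$, is linear in $v$ and in $f$, and satisfies $\sum_i|L_f(v_i)|^p\le K\mathcal E(f)$.

Let $Pf$ be the sequence of values of $L_f$ on the coordinate functionals. By linearity, $v_i(Pf)=L_f(v_i)$. Lemma 4 gives $Pf\in X$ and the required bound. Finally $L_{\hat a}(v)=v(a)$, so $P\hat a=a$. ∎

## 4. Estimates for means

From now on, $g_B$ is the mean of $g$ on a ball $B$, and $A^r$ is the open $r$-neighbourhood of a set $A$. The letter $C$ denotes constants depending only on $n,k,p$.

If $B,B'$ are balls in a domain $D$, Poincaré's inequality along a chain of balls gives
$$|g_B-g_{B'}|\le K(D,B,B')\|\nabla g\|_{L^p(D)}.\tag{2}$$

**Lemma 6.** *Let $n\ge2$, and let $g\in W^{1,p}$ on the indicated set.*

(a) *Let $B_r=B(rc,r)$ with $|c|\le2$, and let $\Gamma=\bigcup_{r_1\le r\le r_2}B_r$. Then*
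$$|g_{B_{r_1}}-g_{B_{r_2}}|\le C\int_\Gamma|y|^{1-n}|\nabla g(y)|\,dy.$$

(b) *Let $I=[b^-,b^+]$ be a segment of length $l$, and let $0<\delta\le\eta\le l$. Put $B^\pm=B(b^\pm,\eta)$. Then*
$$|g_{B^+}-g_{B^-}|\le C\,l^{1-1/p}\delta^{-(n-1)/p}\|\nabla g\|_{L^p(B^+\cup B^-\cup I^\delta)}.$$

*Proof.* We may assume $g$ is smooth. We have $|\frac d{dr}g_{B_r}|\le Cr^{-n}\int_{B_r}|\nabla g|$, and $y\in B_r$ implies $r\ge|y|/3$. Integration gives (a).

For (b), shrink both balls concentrically to radius $\delta$. By the same derivative estimate and Hölder's inequality, this changes the means by at most
$$C\|\nabla g\|_p\int_\delta^\eta r^{-n/p}dr\le C\,l^{1-1/p}\delta^{-(n-1)/p}\|\nabla g\|_p.$$
Sliding the small ball along $I$ changes the mean by at most $C\delta^{1-n}\int_{I^\delta}|\nabla g|$. Hölder's inequality finishes the proof. ∎

For $p=1$, (2) and (b) also hold in $BV$, by strict approximation.

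To treat higher derivatives, put
$$u_z(y)=\sum_{|\alpha|<k}\partial^\alpha u(y)\frac{(z-y)^\alpha}{\alpha!}.$$
The sum telescopes when differentiated in $y$, so
$$|\nabla_y\partial_z^\beta u_z(y)|\le C|z-y|^{k-1-|\beta|}|\nabla^ku(y)|\qquad(|\beta|<k).\tag{3}$$
The averaged Taylor polynomial $\Pi_Bu(z)=(u_z)_B$ reproduces polynomials of degree less than $k$ and commutes with dilations.

## 5. Proof of Theorem B(1)

Take the graph of Proposition 5. Let $V$ be its vertex set, list its edges as $x_m^-x_m^+$ with weights $w_m$, and let $V_m$ be the set of endpoints of the first $m$ edges.

Each vertex will become a branching wire that converges to a Cantor set. Each edge will become a large number of thin necks between two wires.

**Step 1: the wires.** Put $M=2^n$. Fix $\lambda\in(0,1/2)$ with $M\lambda^{n-1}>1$, so that
$$\rho:=M\lambda^{n-kp}>1.$$
Let $Q=[-1,1]^n$, and let $S_1,\dots,S_M$ be the maps $z\mapsto c+\lambda z$ with $c\in\{\pm\frac12\}^n$. For a word $\sigma=i_1\dots i_j$, write $S_\sigma=S_{i_1}\cdots S_{i_j}$. Put
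$$\Sigma=\operatorname{int}Q\setminus\bigcup_iS_iQ,\qquad\mathcal C=\bigcap_j\bigcup_{|\sigma|=j}S_\sigma Q,\qquad\mathcal O=\operatorname{int}Q\setminus\mathcal C.$$

Fix a segment $I=[b^-,b^+]\subset\Sigma$ and a smooth function $\chi$ on $\mathbb R^n$ equal to $0$ near $b^-$ and to $1$ near $b^+$. Choose distinct points $q_x$, $x\in V$, in the relative interior of a facet of $Q$.

For each $m$, choose pairwise disjoint sets $T_{m,x}\subset\overline\Sigma$, $x\in V_m$, each a connected finite union of segments, such that:

- $T_{m,x}\cap\partial\Sigma=\{q_x,S_1q_x,\dots,S_Mq_x\}$;
- $T_{m,x}\cap I=\{b^\pm\}$ if $x=x_m^\pm$, and this intersection is empty otherwise.

To do so, attach short disjoint segments to the prescribed points, and join their free ends for one $x$ at a time. This is possible because finitely many segments cannot disconnect a domain when $n\ge3$. Put $T_{m,x}=\emptyset$ for $x\notin V_m$.

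Choose radii $|I|\ge\eta_1>\eta_2>\dots>0$ so small that the following hold.

- **(a)** The sets $S_\sigma(\Sigma^{2\eta_1})$, $|\sigma|\ge1$, have closures in $\mathcal O$. Two of them meet only if one word is the other followed by one letter. The set $S_\sigma(I^{2\eta_1})$ lies in $S_\sigma\Sigma$ and meets only the one indexed by $\sigma$.
- **(b)** For each $m'\in\{m,m+1\}$, the disjoint compact sets $T_{m,x}\cup\bigcup_iS_iT_{m',x}$, $x\in V$, have disjoint $2\eta_m$-neighbourhoods.
- **(c)** The set $I^{2\eta_m}\cap T_{m,x}^{2\eta_m}$ is empty unless $x=x_m^\pm$. On it, $\chi=0$ if $x=x_m^-$, and $\chi=1$ if $x=x_m^+$.

By self-similarity, (a) holds for small $\eta_1$. Conditions (b) and (c) impose finitely many restrictions on each $\eta_m$.

For $x\in V_m$, the domain $D_{m,x}=T_{m,x}^{\eta_m}$ contains the balls $B(q_x,\eta_m)$, $S_iB(q_x,\eta_m)$ and $S_iB(q_x,\eta_{m+1})$. It also contains $B(b^\pm,\eta_m)$ if $x=x_m^\pm$. Let $K_m\ge1$ be a constant for which (2) holds in every $D_{m,x}$, for all pairs of these balls.

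Now choose levels $1\le j_1<j_2<\cdots$ growing so fast that the numbers
$$\delta_m=(w_m\rho^{-j_m})^{1/(n-1)},\qquad\varepsilon_m=K_m\rho^{-j_m/p}$$
satisfy
$$\delta_m\le\eta_m,\qquad\varepsilon_{m+1}\le\varepsilon_m/2,\qquad w_m^{1/p}\varepsilon_m\le2^{-m}.\tag{4}$$

Let $\Omega_0$ be the union, over all $m$, of the *wire pieces* $S_\sigma D_{m,x}$ with $j_m\le|\sigma|<j_{m+1}$, and of the *necks* $S_\sigma(I^{\delta_m})$ with $|\sigma|=j_m$. Define $\Omega_1$ in the same way with all radii doubled. Both unions are locally finite in $\mathcal O$, and $\overline{\Omega_0}\cap\mathcal O\subset\Omega_1$.

**Step 2: the embedding.** For $f:V\to\mathbb R$, define $\tilde f$ on $\Omega_1$ as follows. It equals $f(x)$ on the wire pieces of $x$. On the necks of edge $m$ it equals
$$f(x_m^-)+\big(f(x_m^+)-f(x_m^-)\big)\,\chi\circ S_\sigma^{-1}.$$
By (a)–(c), $\tilde f$ is well defined and smooth. Edge $m$ has $M^{j_m}$ necks, so scaling gives
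$$\|\tilde f\|_{W^{k,p}(\Omega_0)}^p\le C\|f\|_\infty^p+C\sum_m\rho^{j_m}\delta_m^{n-1}|f(x_m^+)-f(x_m^-)|^p=C\big(\|f\|_\infty^p+\mathcal E(f)\big).\tag{5}$$

**Step 3: a left inverse.** Let $\omega$ be the probability measure on $\mathcal C$ with $\omega(S_\sigma Q)=M^{-|\sigma|}$. For $z\in\mathcal C$, let $z|j$ be the word of length $j$ with $z\in S_{z|j}Q$. For $u\in W^{k,p}(\Omega_0)$, $x\in V_m$ and $j_m\le j<j_{m+1}$, put
$$\tau_{x,j}(u)=\int_{\mathcal C}(u_z\circ S_{z|j})_{B(q_x,\eta_m)}\,d\omega(z).$$

Suppose $A\subset\Sigma^{2\eta_1}$ is open and the sets $S_\sigma A$, $|\sigma|=j$, lie in $\Omega_0$. These sets are disjoint by (a). By (3), scaling and Hölder's inequality,
$$\begin{aligned}\int\|\nabla(u_z\circ S_{z|j})\|_{L^p(A)}\,d\omega(z)&\le C\lambda^{j(k-n/p)}M^{-j}\sum_{|\sigma|=j}\|\nabla^ku\|_{L^p(S_\sigma A)}\\&\le C\rho^{-j/p}\|\nabla^ku\|_{L^p(\bigcup_{|\sigma|=j}S_\sigma A)}.\end{aligned}\tag{6}$$
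Taking $A=D_{m,x}$ gives
$$|\tau_{x,j+1}(u)-\tau_{x,j}(u)|\le CK_m\rho^{-j/p}\|\nabla^ku\|_p.$$
By (4), the limit $\tau u(x)=\lim_j\tau_{x,j}(u)$ exists, and
$$|\tau u(x)-\tau_{x,j_m}(u)|\le C\varepsilon_m\|\nabla^ku\|_p\qquad(x\in V_m).$$

At level $j_m$, use (2) to pass from $B(q_{x_m^\pm},\eta_m)$ to $B(b^\pm,\eta_m)$. Then use Lemma 6(b) on $H_m=B(b^-,\eta_m)\cup B(b^+,\eta_m)\cup I^{\delta_m}$. With $G_m=\bigcup_{|\sigma|=j_m}S_\sigma H_m$, inequality (6) yields
$$|\tau u(x_m^+)-\tau u(x_m^-)|\le C\varepsilon_m\|\nabla^ku\|_p+C\delta_m^{-(n-1)/p}\rho^{-j_m/p}\|\nabla^ku\|_{L^p(G_m)}.$$
The last coefficient equals $Cw_m^{-1/p}$, and the sets $G_m$ are disjoint. By (4),
$$\mathcal E(\tau u)\le C\|\nabla^ku\|_{L^p(\Omega_0)}^p.\tag{7}$$
Also $\tau\tilde f=f$, because $\tilde f$ is constant on each wire. If $k=p=1$, then $u_z=u$, and the same proof gives $\mathcal E(\tau u)\le C|Du|(\Omega_0)$ for $u\in BV(\Omega_0)$.

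**Step 4: enlarging the set.** Take $\psi\in C^\infty(\mathcal O)$ equal to $1$ on $\Omega_0$, with relative support in $\Omega_1$. Put $Jf=\psi\tilde f\in C^\infty(\mathcal O)$.

On each shell $S_\sigma\Sigma$, $|\sigma|\ge0$, we have $\sum_{i\le k}|\nabla^iJf|^p\le A_\sigma\|f\|_\infty^p$ for some constant $A_\sigma\ge1$. Choose finitely many disjoint closed cubes in the open set $S_\sigma\Sigma\setminus\overline{\Omega_0}$ that cover it up to measure $A_\sigma^{-1}(2M)^{-|\sigma|}$.

Remove all these cubes from $\mathcal O$, obtaining an open set $\Omega'\supset\Omega_0$. The boundaries of the shells and the set $\mathcal O\cap\partial\Omega_0$ have measure zero. Hence (5) gives
$$\|Jf\|_{W^{k,p}(\Omega')}^p\le C\big(\|f\|_\infty^p+\mathcal E(f)\big).$$
By Proposition 5 and (7), the maps $a\mapsto J\hat a$ and $u\mapsto P\tau(u|_{\Omega_0})$ are bounded, and their composition is the identity of $X$. Thus $X$ embeds complementably in $W^{k,p}(\Omega')$, and in $BV(\Omega')$ if $k=p=1$.

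**Step 5: making the set a ball.** Fix the centre $q$ of a facet of $Q$. For each $\sigma$, choose a finite polygonal tree $F_\sigma$ whose leaves are $S_\sigma q$, the points $S_\sigma S_iq$, and one boundary point of each cube removed from $S_\sigma\Sigma$. Apart from its leaves, the tree is to lie in the connected open set $\Omega'\cap S_\sigma\Sigma$. Put
$$\Omega=\Omega'\setminus\bigcup_\sigma F_\sigma.$$

The deleted set is relatively closed. Since $n\ge3$, almost every line parallel to a coordinate axis misses it. The characterizations of Sobolev and $BV$ functions by restrictions to lines [AFP, §3.11] give $W^{k,p}(\Omega)=W^{k,p}(\Omega')$ and $BV(\Omega)=BV(\Omega')$.

Any compact subset of $\Omega$ lies in $\Omega\setminus\bigcup_{|\sigma|=j}S_\sigma Q$ for some $j$. The complement of this open set in the $n$-sphere is a finite tree with disjoint piecewise linear (PL) balls attached at its leaves, one of them being the exterior of $Q$. This polyhedron is collapsible.

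A regular neighbourhood of a collapsible polyhedron is a PL ball, and the closure of the complement of a PL $n$-ball in the $n$-sphere is a PL ball [RS, Ch. 3]. Taking a small regular neighbourhood shows that every compact subset of $\Omega$ lies in the interior of a closed $n$-cell contained in $\Omega$. So $\Omega$ is an increasing union of open $n$-cells. By Brown's theorem [B], it is an open $n$-cell. ∎

## 6. Proof of Theorem B(2)

Here $n=2$ and $k\ge2$. Disjoint wires cannot cross in the plane. We instead store each coordinate of $a\in X$ as a jump of the derivatives of order $k-1$ across a polygonal curve. Write the functionals of Lemma 4 as
$$v_m(a)=\sum_{x\le N_m}v_{m,x}a_x,\qquad 1\le N_1<N_2<\cdots.$$

**Step 1: piecewise polynomials.** Put $\kappa=2^{2/p-k+1/2}$ and $\gamma=\kappa^{1/(k-1)}$. For a function $u$, let $u^{[j]}(z)=\kappa^{-j}u(2^{-j}z)$. Then
$$\|\nabla^iu\|_{L^p(2^{-j}A)}=2^{j(i-k+1/2)}\|\nabla^iu^{[j]}\|_{L^p(A)}.\tag{8}$$

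Let $\Theta$ be the open triangle with vertices $0,e_1,e_2$. With $b_i=(1-i/6)e_1$, put
$$\Delta_i=\operatorname{conv}(e_2,b_{i-1},b_i)\quad(i=1,2,3),\qquad\Delta_4=\operatorname{conv}(e_2,e_1/2,e_2/2).$$
The four triangles $2^{-j}\Delta_i$ form *level* $j\ge0$. Together, the levels triangulate $\overline\Theta\setminus\{0\}$ as a chain. Consecutive triangles share a segment joining the two axes, which we call a *rung*.

For each integer $x\ge1$, let $h_x$ be the continuous function on $\overline\Theta\setminus\{0\}$ that is affine on $\Delta_1\cup\Delta_2\cup\Delta_3$ and on $\Delta_4$, and satisfies
$$h_x(e_2)=1,\qquad h_x(e_1)=-x,\qquad h_x(z/2)=\gamma h_x(z).$$
Let $\Lambda$ be affine on each triangle, equal to $1$ at $b_2$ and to $0$ at all other vertices. Extend it by zero outside $\Delta_2\cup\Delta_3$.

Choose $z_m$ on the rung $[e_2,b_1]$ with $h_{N_m}(z_m)>0>h_{N_m+1}(z_m)$. Put
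$$\beta_{m,x}=c_m2^xv_{m,x}h_x(z_m)^{2-k}\quad(x\le N_m),\qquad\beta_{m,x}=0\quad(x>N_m),$$
where $c_m>0$ is so small that all $|\beta_{m,x}|<1/6$.

Levels $1\le j_1<j_2<\cdots$ will be chosen in Step 4. Say that level $j_m$ has *type* $m$, and that all other levels have type $0$. For $a\in\ell_\infty$, define
$$H_x(z)=h_x(z)+\sum_m\gamma^{j_m}\beta_{m,x}\Lambda(2^{j_m}z),\qquad g_a=\sum_xa_x2^{-x}(H_x)_+^{k-1}.$$

Each $H_x$ is positive on the vertical axis and negative on the horizontal axis. In $\Theta$ we have $H_1>H_2>\cdots$ and $H_x\to-\infty$ locally uniformly. Put $H_0=1$. The *plate of row* $x\ge0$ in a triangle is the part of its interior where $H_x>0>H_{x+1}$.

Plates are open convex polygons and form a locally finite family in $\Theta$. After magnification by $2^j$, the plates of level $j$ depend only on its type. The function $g_a$ has the following properties.

- It is continuous, vanishes on row $0$, and is a polynomial of degree less than $k$ on each plate.
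- Within a triangle, its polynomials in rows $x$ and $x-1$ differ by $a_x2^{-x}H_x^{k-1}$.
- On the magnified plates of level $j$, all derivatives of $g_a^{[j]}$ are bounded by $C\|a\|_\infty$, since $\sum_x 2^{-x}x^{k-1}<\infty$.

By (8), the $W^{k,p}$ norm of $g_a$ on the union of the open plates is therefore at most $C\|a\|_\infty$.

At magnified level $j_m$, the polynomials of $g_a^{[j_m]}$ in row $N_m$ of $\Delta_2$ and $\Delta_1$ differ by
$$q=\sum_{x\le N_m}a_x2^{-x}\big((h_x+\beta_{m,x}\Lambda)^{k-1}-h_x^{k-1}\big),$$
where the affine pieces are taken from $\Delta_2$. Hence
$$q(z_m)=0,\qquad\nabla q(z_m)=c_mv_m(a)\,\xi,\qquad\xi:=(k-1)\nabla\Lambda|_{\Delta_2}\ne0.\tag{9}$$

**Step 2: the domain.** Mark the following distinct points in the relative interiors of sides common to two plates:

- two *joints of order $k-2$* on each side between consecutive rows;
- $k$ *joints of order $0$* on each side between two plates of the same row $x\ge1$;
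- the *gauges* $2^{-j_m}z_m$.

Also choose a disc $B_P$ with closure in each plate $P$, and write $\Pi_P=\Pi_{B_P}$. Make these choices depend, after magnification, only on the type of the level. The rung between levels $j$ and $j+1$ is assigned to level $j$. Lengths at a marked point are measured in the magnified picture of its level.

Let $z$ be a marked point between plates $P^-$ and $P^+$. Let $10r_z$ be its distance to the union of the other marked points on the same side, the other sides of $P^\pm$, and the discs $B_{P^\pm}$. The discs $B(z,4r_z)$ are pairwise disjoint. Use orthonormal coordinates $(s,t)$ centred at $z$, with $P^\pm\subset\{\pm s>0\}$.

Each marked point receives parameters $0<\delta\le l\le r_z/4$, subject to these rules:
$$(l\delta)^{1/p}=l^{k-i}\quad\text{at a joint of order }i;\tag{10}$$
$$l=l_m:=\min(r_z/4,\,2^{-m}c_m),\qquad 2^{j_m/2}c_m\,l^{1-k}(l\delta)^{1/p}=1\quad\text{at gauge }m.\tag{11}$$
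At a joint, $\delta\le l$ holds because $l\le1$ and $(k-i)p\ge2$. At gauge $m$, the length $l_m$ does not depend on $j_m$, so $\delta\le l$ holds once $j_m$ is large.

Start with the union of all plates and of the open sides common to two plates of row $0$. At each marked point, delete the set $\{|s|\le l,\ \delta\le|t|\le l\}$ and add the segment $\{s=0,\ |t|<\delta\}$. The result is a bounded domain $\Omega\subset\Theta$. At each marked point the two plates are connected by the *neck* $\{|s|<l,\ |t|<\delta\}$.

**Step 3: an estimate at a marked point.** In the magnified picture, for $u\in W^{k,p}(\Omega)$ and $0\le i<k$,
$$|\nabla^i(\Pi_{P^+}u-\Pi_{P^-}u)(z)|\le\Big(K\,l^{\min(0,k-2-i)}+C\,l^{k-i}(l\delta)^{-1/p}\Big)\|\nabla^ku\|_{L^p(\Omega\cap(P^+\cup P^-))}.\tag{12}$$
Here $K$ depends on the local arrangement of plates, discs and marked points. It does not depend on any of the parameters $l,\delta$.

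To prove this, let $g=\partial_z^\beta u_z$ with $|\beta|=i$. Then $\partial^\beta\Pi_Pu(z)=g_{B_P}$. In the local coordinates, (3) gives $|\nabla g(y)|\le C|y|^{k-1-i}|\nabla^ku(y)|$. Put $B_r^\pm=B((\pm2r,0),r)$, and compare means in three stages.

1. Pass from $B_{P^\pm}$ to $B_{r_z}^\pm$ by (2). Use the fixed domain obtained from $P^\pm$ by deleting $\overline B(z',r_{z'}/2)$ at all its marked points $z'$. This domain lies in $\Omega$ for every choice of parameters.
2. Pass from $B_{r_z}^\pm$ to $B_l^\pm$ by Lemma 6(a). The intervening discs lie in $\Omega\cap\{|s|>l\}$. The error is at most $C\int|y|^{k-2-i}|\nabla^ku|$ over their union.
3. Compare $B_l^+$ and $B_l^-$ by Lemma 6(b), on a set where $|y|\le3l$.

The first two stages give the first term of (12), and the third gives the second.

**Step 4: the left inverse and the choice of levels.** Let $j_m\le j<j_{m+1}$. In the picture magnified by $2^j$, consider the finitely many plates of rows $0,\dots,N_m$ in the five triangles $\Delta_1,\dots,\Delta_4,\frac12\Delta_1$.

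The types of levels $j-1,j,j+1$ belong to $\{0,m-1,m,m+1\}$. So for each $m$ the possible local arrangements belong to a finite list that does not depend on the choice of levels. Below, $K_m$ denotes constants that may depend on $m$, but not on the levels or on the sizes of the joints.

Let $\pi=(\pi_P)$ be a family of polynomials of degree less than $k$ indexed by these plates. Its *defects* are the following linear functionals of $\pi$:

- at each joint of order $i$ between two of these plates, the derivatives of order at most $i$ of $\pi_{P^+}-\pi_{P^-}$;
- for adjacent plates $P,P'$ of row $0$, the coefficients of $\pi_P-\pi_{P'}$.

*Claim. If all defects vanish, there are a polynomial $\pi_0$ and $a\in\mathbb R^{N_m}$ such that $\pi_P=\pi_0+g_a^{[j]}$ on each of these plates.*

The plates of row $0$ carry a common polynomial $\pi_0$. Within a triangle, the difference between rows $x$ and $x-1$ is homogeneous of degree $k-1$ about each of the two joints. It is thus invariant under translation by their difference, and hence constant in that direction. So it is a multiple of the $(k-1)$-th power of the magnified affine piece of $H_x$.

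In each row, the polynomials on the two sides of a rung agree at $k$ points, hence on its whole line. The two affine pieces of $H_x$ also agree on that line, and are not identically zero there. The multiples are therefore the same in consecutive triangles. This proves the claim.

Let $P_x$ be the plate of row $x$ in $\Delta_1$; it does not depend on the type. Fix a linear functional $\phi_x$ on polynomials that takes the value $1$ on $2^{-x}(h_x|_{\Delta_1})^{k-1}$. For $u\in W^{k,p}(\Omega)$, put $\pi_P=\Pi_Pu^{[j]}$ and
$$\tau_{x,j}(u)=\phi_x(\pi_{P_x}-\pi_{P_{x-1}})\qquad(x\le N_m).$$
By (12) and (10), by (2) for row $0$, and by (8), every defect of this family is at most $K_m2^{-j/2}\|\nabla^ku\|_p$.

The number $\tau_{x,j+1}(u)$ is also a linear functional of $\pi$, through the plates of $\frac12\Delta_1$. On the families in the claim, both functionals equal $a_x$. Their difference is therefore a linear combination of the defects, and
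$$|\tau_{x,j+1}(u)-\tau_{x,j}(u)|\le K_m2^{-j/2}\|\nabla^ku\|_p.\tag{13}$$

Now let $j=j_m$, and let $P^-\subset\Delta_1$ and $P^+\subset\Delta_2$ be the plates at the gauge. By the claim and (9), the components of
$$\nabla(\pi_{P^+}-\pi_{P^-})(z_m)-c_mv_m\big((\tau_{x,j_m}(u))_x\big)\,\xi$$
are also linear combinations of the defects. Apply (12) with $i=1$, and then (11) and (8). Writing $G_m$ for the part of $\Omega$ in level $j_m$, we obtain
$$\big|v_m\big((\tau_{x,j_m}(u))_x\big)\big|\le K_m2^{-j_m/2}\|\nabla^ku\|_p+C\|\nabla^ku\|_{L^p(G_m)}.\tag{14}$$

Fix $K_m\ge1$ for which both (13) and (14) hold. Choose the levels so that $\delta\le l$ at every gauge, and so that $\varepsilon_m=K_m2^{-j_m/2}$ satisfies
$$\varepsilon_{m+1}\le\varepsilon_m/2,\qquad\Big(1+\sum_x|v_{m,x}|\Big)\varepsilon_m\le2^{-m}.$$
By (13), $(\tau u)_x=\lim_j\tau_{x,j}(u)$ exists. For $x\le N_m$ it differs from $\tau_{x,j_m}(u)$ by at most $C\varepsilon_m\|\nabla^ku\|_p$. Thus (14) gives
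$$|v_m(\tau u)|\le C2^{-m}\|\nabla^ku\|_p+C\|\nabla^ku\|_{L^p(G_m)}.$$
The sets $G_m$ are disjoint up to null sets. By Lemma 4, $\tau$ is a bounded linear map from $W^{k,p}(\Omega)$ to $X$, whatever the sizes of the joints.

**Step 5: the embedding.** Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,-\frac12]$ and $\chi=1$ on $[\frac12,\infty)$. For $a\in X$, let $Ja=g_a$ outside the necks. On a magnified neck at level $j$, put
$$(Ja)^{[j]}=\pi^-+\chi(s/l)\,q,\qquad q=\pi^+-\pi^-,$$
where $\pi^\pm$ are the polynomials of $g_a^{[j]}$ on the two sides. Then $Ja$ is smooth in $\Omega$ and linear in $a$.

By Taylor's formula, Leibniz's rule and (8), the $W^{k,p}$ norm of $Ja-g_a$ on the two open halves of the actual neck is at most
$$C\,2^{j/2}(l\delta)^{1/p}\sum_{r<k}l^{r-k}|\nabla^rq(z)|.\tag{15}$$
Recall that $|\nabla^rq(z)|\le C\|a\|_\infty$ for all $r$.

At a joint of order $i$, the terms with $r\le i$ vanish, by the properties of $g_a$ in Step 1. By (10), the quantity (15) is at most $C2^{j/2}l\|a\|_\infty$. Choose the lengths of the countably many joints so that the sum of the numbers $2^{j/2}l$ is at most $1$.

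At gauge $m$, (9) and (11) bound (15) by $C(|v_m(a)|+2^{-m}\|a\|_\infty)$.

The necks are disjoint. Together with the bound on the plates from Step 1, this gives
$$\|Ja\|_{W^{k,p}(\Omega)}^p\le C\|a\|_\infty^p+C\sum_m|v_m(a)|^p\le C\|a\|_p^p.$$
Finally, $Ja=g_a$ on every disc $B_P$, so $\tau_{x,j}(Ja)=a_x$. Hence $\tau J$ is the identity of $X$. ∎
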